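# Uniqueness of tangent cones at every point of a three-dimensional area-minimizing current

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a three-dimensional locally area-minimizing integral current, of any codimension, has exactly one tangent cone at each interior point. Nothing is assumed about the multiplicity or the singularities of the cone. In particular, at every branch point the tangent plane is unique and is the only tangent cone. The theorem also holds for almost minimizers. It follows from an epiperimetric inequality for arbitrary two-dimensional cycles in a sphere. The main step shows that a cycle violating this inequality can be replaced, at a controlled cost, by a branched surface of bounded genus.

**Contents.** 1. Introduction. 2. Earlier work: a comparison. 3. Preliminaries. 4. A gradient inequality for surfaces of bounded genus. 5. Blow-ups of sheets relative to a minimal graph. 6. Unique continuation for sheet separation. 7. Scales at which sheets merge. 8. Approximation by surfaces of bounded genus. 9. Proof of the main theorem.

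## 1. Introduction

### 1.1. Historical context and the main result

Rescaling an $n$-dimensional area-minimizing integral current about an interior point produces, along subsequences, area-minimizing cones. Whether the cone can depend on the subsequence is one of the oldest questions in the subject. White [Whi] proved that it cannot when $n=2$.

For $n\ge3$ the general results are of two kinds. Simon [Sim], after Allard and Almgren [AA], proved uniqueness when one tangent cone has multiplicity one and a smooth link. Krummel and Wickramasekera [KW1, KW2], and independently De Lellis, Minter and Skorobogatova [DMS], proved uniqueness at $\mathcal H^{n-2}$-almost every point. These results allow a given branch point to have two tangent planes, or a tangent plane together with a non-planar tangent cone. The decomposition of the singular set in [KW1] is designed to work around this possibility.

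We settle the question for $n=3$. Following [DSS1], call a three-dimensional integral current $T$ *almost minimizing* at $x$ if there are $C_0,\alpha>0$ such that
$$\|T\|(\mathbf B_r(x))\le\|T+\partial W\|(\mathbf B_r(x))+C_0r^{3+\alpha}$$
for all small $r$ and all integral currents $W$ supported in $\mathbf B_r(x)$. This includes area minimizers in Riemannian manifolds and semicalibrated currents [DSS1, Proposition 0.4].

**Theorem 1.1.** *Let $T$ be a three-dimensional integral current in $\mathbb R^{N+1}$ which is almost minimizing at $x\in\operatorname{spt}T\setminus\operatorname{spt}\partial T$. Then $T$ has a unique tangent cone at $x$.*

The proof also gives the following.

**Theorem 1.2.** *For each $N$, the densities of three-dimensional area-minimizing cones in $\mathbb R^{N+1}$ have no finite accumulation point.*

The argument uses conformal parametrizations of two-dimensional links. It does not decide uniqueness for $n\ge4$, and its constants are not effective.

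### 1.2. An epiperimetric inequality without a model cone

Let $\mathbb S$ be the unit sphere of $\mathbb R^{N+1}$. A *cycle* is a two-dimensional integral cycle supported in $\mathbb S$. For a cycle $S$ put
$$\mathcal V(S)=\min\{\mathbf M(W):\partial W=S\},\qquad \Phi(S)=\tfrac13\mathbf M(S)-\mathcal V(S)\ge0 .$$
Thus $\Phi(S)$ measures how far the cone over $S$ is from minimizing.

Let $\log^{(l)}$ be the $l$-fold logarithm, and set
$$\varphi_l(e)=1/\log^{(l)}(1/e),\qquad \psi_l=1/\varphi_l' .$$
For example, $\psi_1(e)=e\log^2(1/e)$. Near $0$ each $\psi_l$ is increasing and concave, $1/\psi_l$ is integrable, and $\psi_{l+1}=o(\psi_l)$.

**Theorem 1.3.** *For every $N$ and $A>0$ there are $l$ and $\varepsilon>0$ such that every cycle $S$ with $A<\mathbf M(S)<A+\varepsilon$ satisfies*
$$\Phi(S)\ge\psi_l(\mathbf M(S)-A)^2 .$$

### 1.3. Reduction to bounded genus

For $\delta>0$, call $(S,\delta)$ *admissible* if $\Phi(S)\le\delta$ and
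$$\Phi(S')\ge\Phi(S)-\tfrac1{10}|\mathbf M(S')-\mathbf M(S)|\quad\text{for every cycle }S'.$$
A selection argument reduces Theorem 1.3 to admissible pairs. These are handled by the next two theorems, in which $H$ denotes mean curvature in $\mathbb S$.

**Theorem 1.4.** *Let $(S_i,\delta_i)$ be admissible, with $\mathbf M(S_i)$ bounded and $\delta_i\to0$. Along a subsequence there are $p>1$, $C$, and branched immersions $u_i:\Sigma_i\to\mathbb S$ of closed oriented surfaces, with bounded genus and boundedly many components, such that*
$$|\operatorname{Area}(u_i)-\mathbf M(S_i)|\le C\delta_i,\qquad \|H_{u_i}\|_{L^p}\le C\sqrt{\delta_i}.$$

**Theorem 1.5.** *Let $u_i:\Sigma_i\to\mathbb S$ be branched immersions of closed oriented surfaces, with bounded genus and boundedly many components. Suppose that $\operatorname{Area}(u_i)\to A$ and $\|H_{u_i}\|_{L^p}\to0$ for some $p>1$. Along a subsequence there are $l$ and $C$ such that*
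$$\psi_l(|\operatorname{Area}(u_i)-A|)\le C\|H_{u_i}\|_{L^p}.$$

Theorem 1.4 is the heart of the paper. A mass bound gives no local genus bound, as the curves $w^2=\epsilon P(z)$ with $\deg P$ large show, so we must use the fact that $S_i$ is closed. At scale $r$ we ignore separations between sheets that are smaller than $\sqrt{\delta_i}\,r^\beta$, for a small $\beta>0$. Larger separations blow up to Dirichlet minimizers (Section 5) and obey a unique continuation principle (Section 6). A downward induction on multiplicity shows that they vanish at only boundedly many places and scales (Section 7). The smaller separations are then collapsed (Section 8).

## 2. Earlier work: a comparison

White's proof uses an epiperimetric inequality near a sum of planes. Engelstein, Spolaor and Velichkov [ESV] proved a logarithmic one near any smooth cone of multiplicity one. In Theorem 1.3 the limiting link may have multiplicity, branch points and tangencies. The fine structure theory of [KW3, KW4] concerns branch points with decay to a tangent plane, and is not used here.

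Theorem 1.4 may be viewed as a uniform version, with errors, of the regularity theorem of Chang [Cha] and of De Lellis, Spadaro and Spolaor [DSS3]. Related genus bounds for pseudoholomorphic curves were proved by Doan and Walpuski [DW]. One obstacle is that an entire area-minimizing surface might have handles escaping to infinity. Edelen, Franco Reyna and Minter [EFM] excluded this for density two, using the planar frequency of [KW1]. Section 6 supplies what we need for all densities.

Several techniques are borrowed.

- The selection argument is in the spirit of Cicalese and Leonardi [CL].
- The collapsing competitor in Lemma 5.1 comes from Hardt and Simon [HS], as presented in [KW1].
- Lemma 5.2 is a simple form of Almgren's center manifold [Alm].
- Section 6 is a Carleman version of the frequency computations in [Alm, GL, KW1].
- The induction in Lemma 7.3 resembles that of Naber and Valtorta [NV].
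- Lemma 4.2 uses the loop group method [Uhl, DPW]. Opening nodes by this method, with $t\log t$ as a variable, is due to Traizet [Tra]. The boundary formula for energy is modelled on [HHT].

Gradient inequalities near special bubble trees were obtained in [MRS, Rup, RWW]. Theorem 1.5 is a tool of the same type, and we prove it in full.

## 3. Preliminaries

### 3.1. General notation

We may assume $N\ge3$. We write $\mathbf B_r(x)$ for Euclidean balls and $D_r$ for planar discs. The space of unordered $k$-tuples carries the usual metric $\mathcal G$.

### 3.2. Results quoted from the literature

**(R1)** The singular set of an $n$-dimensional area minimizer has dimension at most $n-2$ [Alm]. Hence the singular set of a two-dimensional minimizer, or of the link of a three-dimensional minimizing cone, has zero length.

**(R2)** A two-dimensional minimizing cone is a sum of planes with multiplicities, meeting only at the vertex. A two-dimensional minimizer, or a link as in (R1), lies in $\mathbf B_r(x)$ within $Cr^{1+c}$ of such a cone for small $r$ ([Whi], [DSS1, Theorem 3.1]). An entire two-dimensional minimizer of quadratic area growth lies in $\mathbf B_r(0)$ within $Cr^{1-c}$ of such a cone for large $r$ ([Riv]; see [EFM, Theorem 2.13]).

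**(R3)** Let $R$ be an integral 2-current without boundary in a cylinder, projecting to $k$ times the base. Put $\mathsf t=|\vec R-e_1\wedge e_2|$. Let $K_\lambda$ be the set where the maximal function of the projection of $\mathsf t^2\|R\|$ is at most $\lambda<1$. If the excess is small compared with $\lambda$, then in the interior $R$ coincides over $K_\lambda$ with a $k$-valued graph of Lipschitz constant $C\sqrt\lambda$. The measure of the complement of $K_\lambda$, and the mass above it, are at most $C\lambda^{-1}\int\mathsf t^2$ [DS2].

**(R4)** Suppose in addition that $\mathbf M(R)\le\mathbf M(R+\partial W)+C_*\mathbf M(W)$ for all $W$, and that the scale-invariant excess $E$ over $D_{4r}$ is small. Then over $D_r$ the current agrees with a graph of Lipschitz constant $CE^{\beta_0}$, apart from mass $C(E+r^2)^{1+\beta_0}r^2$. Here $\beta_0>0$ [DSS2, Theorem 1.4].

**(R5)** Multi-valued Dirichlet minimizers on planar domains are continuous and satisfy the inner and outer variation identities. Bounded families are compact. Away from a set of dimension zero they consist locally of harmonic sheets which are disjoint or identical [Alm, DS1].

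**(R6)** Let $f$ be $C^1$ on a bounded open set and definable in $\mathbb R_{\rm an,exp}$. Then for some $l$ we have $\psi_l(|f|)\le C|\nabla f|$ wherever $|f|$ is small.

Indeed, [Kur, Theorem 1] gives a definable increasing $\Psi$ with $\Psi(0^+)=0$ and $\Psi'(|f|)|\nabla f|\ge c$. Definable functions are bounded by iterated exponentials [vdDM], so $\Psi\le\varphi_l$ near $0$ for some $l$. The definable function $\varphi_l-\Psi$ is monotone near $0$, so $\Psi'\le\varphi_l'$.

### 3.3. Admissible cycles

**Lemma 3.1.** *Let $(S,\delta)$ be admissible.*

*(i) There is an absolute constant $C_*$ with $\mathbf M(S)\le\mathbf M(S+\partial W)+C_*\mathbf M(W)$ for all integral currents $W$ in $\mathbb R^{N+1}$.*

*(ii) Let $S_t$, $0\le t\le1$, join $S$ to $S'$ through finitely many Lipschitz homotopies in $\mathbb S$. Suppose the area of $S_t$, counted without cancellation, is at most $\mathbf M(S)+\mathsf m$, where $\mathsf m\ge0$. Let $\mathsf k$ be the integral of the squared velocity over area and time. Then for $0<h\le\frac12$,*
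$$\mathbf M(S)-\mathbf M(S')\le C(h\delta+h\mathsf m+\mathsf k/h).\tag{3.1}$$

*(iii) $\int|H|^2\,d\|S\|\le C\delta$.*

*Proof.* Let $S'$ be a cycle with $g=\mathbf M(S)-\mathbf M(S')\ge0$. Admissibility gives $\mathcal V(S')\le\mathcal V(S)-g/5$. If $\partial W$ is the difference of $S$ and the dilate of $S'$ by $1-h$, then $\mathcal V(S)\le\mathbf M(W)+(1-h)^3\mathcal V(S')$. Hence
$$(1-h)^3g/5\le\mathbf M(W)-\big(1-(1-h)^3\big)\big(\tfrac13\mathbf M(S)-\delta\big).\tag{3.2}$$
For (ii), let $W$ be swept out by the dilates of $S_t$ by $1-ht$, and use $\sqrt{h^2+v^2}\le h+v^2/2h$.

With $h=0$, (3.2) proves (i), with constant $5$, when $W$ lies in $\mathbb S$. In general let $W$ minimize $\mathbf M(S+\partial W)+C_*\mathbf M(W)$. We may take $W$ in the closed unit ball. Put $S'=S+\partial W$ and $d=1-|x|$. Comparison with $W\llcorner\{d<t\}$ gives $\|S'\|(\{d\ge t\})\le\mathbf M\langle W,d,t\rangle$ for almost every $t$. Thus $\int d\,d\|S'\|\le\mathbf M(W)$.

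Cut $W$ at a level $t\in(\frac14,\frac12)$ whose slice has mass at most $4\mathbf M(W)$, and project the outer part radially to $\mathbb S$. The result $W'$ satisfies $\mathbf M(W')\le8\mathbf M(W)$ and $\mathbf M(S+\partial W')\le\mathbf M(S')+C\mathbf M(W)$, with $C$ absolute. This proves (i) for $C_*=C+40$.

By (i), $H$ is bounded. Apply (3.1) to the flow of $hX$, for $X$ tangent to $\mathbb S$, divide by $h$, and let $h\to0$. We obtain $\int H\cdot X\le C(\delta+\int|X|^2)$, which gives (iii). ∎

### 3.4. Sequences, windows and pieces

In Sections 5–8 we fix a sequence as in Theorem 1.4 and a free ultrafilter, and we drop the index $i$. Points, radii and sets are sequences. Statements are to hold for almost all $i$, and limits are taken along the ultrafilter. A *constant* does not depend on $i$. We write $a\lesssim b$ if $a\le Cb$ for a constant $C$, $a\simeq b$ if $a\lesssim b\lesssim a$, and $a\ll b$ if $a/b\to0$. Choosing a diagonal sequence of counterexamples gives the following principle.

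**(U1)** If a quantity is bounded along every sequence chosen from given sets, it is bounded on those sets by one constant. If this is known only along sequences for which another quantity tends to $0$, it holds uniformly wherever that quantity is below a suitable positive constant.

By Lemma 3.1(i) and monotonicity, there is an integer $Q$ with $cr^2\le\|S\|(\mathbf B_r(x))\le Q\pi r^2$ for $x\in\operatorname{spt}S$ and $r\le1$.

A *window* is a pair $(x,r)$ with $x\in\operatorname{spt}S$ and $0<r\le1$. When counting windows we identify $(x,r)$ and $(x',r')$ if $r\simeq r'$ and $|x-x'|\lesssim r$. The rescalings of $S$ in a window converge as currents, as measures and in local Hausdorff distance. The limit is an entire area minimizer if $r\ll1$, and a rescaled link of a minimizing cone if $r\simeq1$. By (R2) its densities are integers.

A *piece* of $S$ in an open set $U$ is the restriction of $S$ to a relatively open and closed subset of $\operatorname{spt}S\cap U$. It has no boundary in $U$ and inherits Lemma 3.1(i) and (iii). By the lower mass bound, the components of $\operatorname{spt}S\cap U$ are locally finite, so they define pieces. Let $Z(x,r)$ be the component of $x$ in $\operatorname{spt}S\cap\mathbf B_r(x)$.

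**(U2)** Suppose a constant $c_x>0$ is given for each $x$ in a subset of $\operatorname{spt}S$ of diameter $\lesssim r$. Then finitely many of the sets $Z(x,c_xr)$ cover the subset.

To see this, measure the distance between two points by the least diameter of a connected subset of $\operatorname{spt}S$ containing both, divided by $r$ and truncated at $1$. The mass bounds make these metric spaces uniformly totally bounded, so their ultralimit is compact.

The distance from $x$ to the $k$-th nearest sheet is measured by
$$\sigma_k(x)=\inf\big(\{1\}\cup\{t>0:\|S\|(\mathbf B_t(x))\ge(k-\tfrac12)\pi t^2\}\big).$$
Thus $0=\sigma_1\le\dots\le\sigma_{Q+1}=1$. By monotonicity and integrality of densities,
$$\begin{aligned}\sigma_k(x)\ll t&\iff\text{the limit in }(x,t)\text{ has density}\ge k\text{ at }0,\\ \sigma_k(x)\lesssim t&\iff\text{it has density}\ge k\text{ at infinity}\qquad(t\ll1).\end{aligned}\tag{3.3}$$
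In particular
$$\sigma_k(z')\le C(\sigma_k(z)+|z-z'|).\tag{3.4}$$
For a piece $R$, define $\sigma_k^R$ in the same way using $\|R\|$. We call $R$ a *$k$-piece* at $(x,r)$ if it is a piece in a ball $\mathbf B_{cr}(x)$ and its limit has density $k$ at $0$. On a smaller ball its density ratios are below $k+\frac12$, and $\sigma^R_k\lesssim r$. Statements (3.3) and (3.4) apply there to $\sigma^R_j$ for $j\le k$, the second equivalence requiring $t\ll r$.

Finally, put
$$\theta(r)=\sqrt\delta\,r^\beta .$$
Here $\beta=\beta(N,Q)$ satisfies $0<2\beta<1/Q!$ and is small enough for Lemmas 5.4 and 5.6. A real number is *resonant* if it belongs to $\frac1{Q!}\mathbb Z$.

## 4. A gradient inequality for surfaces of bounded genus

This section proves Theorem 1.5, and its notation is independent of the later sections. Since $\psi_l$ is subadditive, we may assume $\Sigma_i$ connected. Give $\Sigma_i$ the induced conformal structure and put $\eta_i=\|H_{u_i}\|_{L^p}$.

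### 4.1. Compactness

For a compact connected $D\subset\Sigma_i$ of small area, the Sobolev inequality [MS] and the diameter bound [Miu] give
$$\operatorname{Area}(D)^{1/2}+\operatorname{diam}u_i(D)\le C\Big(\operatorname{length}(\partial D)+\int_D|H|\Big).\tag{4.1}$$
Branch points are handled by removing small discs. If $A=0$, (4.1) proves the theorem, so assume $A>0$.

We recall the description of curves near a stable marked nodal curve $\Sigma_0$; see [RS]. Remove two coordinate discs at each node to obtain a compact surface $X$. Vary the conformal structure in the interior of $X$, analytically in a finite-dimensional parameter $\xi$. At each node glue in
$$\mathcal N_t=\{zw=t,\ |z|\le1,\ |w|\le1\}.$$
Every curve near $\Sigma_0$ in the Deligne–Mumford topology is one of the resulting curves $\Sigma_{\xi,t}$.

**Lemma 4.1.** *Along a subsequence, $\Sigma_i=\Sigma_{\xi_i,t_i}$ for such a family, with $(\xi_i,t_i)\to0$. Away from the nodes, $u_i$ converges uniformly and in $W^{1,2}$ to a harmonic map $u_0$ on the normalization of $\Sigma_0$. The limiting area and diameter of the image of $\{|z|,|w|<r\}$ tend to $0$ with $r$.*

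*Proof.* Mark three points and pass to a stable limit, together with a limit of the area measures. By the Courant–Lebesgue lemma, an atom is surrounded by curves with short images. By (4.1), its mass $m$ is at least a fixed $\varepsilon_0>0$.

If the atom is at a smooth point, take a smallest nearby coordinate disc of area $m-\varepsilon_0/2$, and mark its centre and a boundary point. In the new limit the atom is replaced by atoms of mass at most $m-\varepsilon_0/2$. If the atom is at a node, mark a point on a circle of the neck which halves the area. The new atoms at nodes have mass at most $m/2$, and the others are at smooth points.

After finitely many steps there are no atoms. Now (4.1) and the Courant–Lebesgue lemma give equicontinuity and the statement about necks. Since $\Delta u_i$ is bounded in $L^1$, uniform convergence implies local $W^{1,2}$ convergence. The limit is continuous and weakly harmonic, hence smooth. ∎

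### 4.2. Analytic dependence on the neck

Put $L=\log(1/|t|)$ and $\mathsf p(t)=(t,\,tL,\,1/L)\in\mathbb C^2\times\mathbb R$.

**Lemma 4.2.** *Fix $e\in\mathbb S$. For small $t$, and boundary data in $H^{3/2}(S^1;\mathbb S)^2$ near $e$, there is a harmonic map of small range on $\mathcal N_t$ with these data. Its energy and its normal derivatives in $H^{1/2}$ are real-analytic functions of the data and of $\mathsf p(t)$. These functions are defined on a full neighbourhood of $\mathsf p=0$. At $\mathsf p=0$ they are the energy and normal derivatives of the two small harmonic discs with the given data.*

*Proof.* Let $\iota=I-2ee^T$. The map $u\mapsto(I-2uu^T)\iota$ embeds a neighbourhood of $e$ homothetically in $U(N+1)$. Its image is the fixed set, near $I$, of the isometries $g\mapsto\bar g$ and $g\mapsto\iota g^{-1}\iota$. Harmonic maps of small range are determined by their boundary values [JK]. It therefore suffices to treat the target $U(N+1)$.

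*Loops.* Consider matrix loops $\sum c_j\lambda^j$ with $\sum|c_j|<\infty$. By the inverse function theorem, each loop $\Xi$ near $I$ factors analytically as $\Xi=EB$. Here $E$ is unitary for $|\lambda|=1$, $E(1)=I$, and $B=B_0(I+\lambda B_1+\cdots)$ has no negative powers. Put $\Psi(\Xi)=E(-1)$ and $D=z\partial_z$.

Suppose $\Xi$ is holomorphic in $z$ and $\zeta=\Xi^{-1}D\Xi$ has no powers below $\lambda^{-1}$. From $E^{-1}dE=B\,\Xi^{-1}d\Xi\,B^{-1}-dB\,B^{-1}$ and unitarity,
$$E^{-1}dE=(\lambda^{-1}-1)a\,\frac{dz}z-(\lambda-1)a^*\frac{d\bar z}{\bar z},\qquad a=B_0\zeta_{-1}B_0^{-1},\quad a^*=B_0(\bar DB_1)B_0^{-1}.\tag{4.2}$$
Flatness for all $\lambda$ implies that $E(-1)$ is harmonic. In cylindrical coordinates its energy density is a constant multiple of
$$\operatorname{tr}(aa^*)=\bar D\operatorname{tr}(\zeta_{-1}B_1).\tag{4.3}$$

*Construction.* Let $\mathcal H$ be the space of series $f_0+\sum_{n\ge1}(f_nz^n+f_{-n}w^n)$ with $\sum(1+|n|)^3|f_n|^2<\infty$. Multiplication subject to $zw=t$ is bounded on $\mathcal H$ and holomorphic in $t$. So are the two boundary traces.

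We seek $\Xi=z^MG$. Here $G=I+\sum_{j\ge1}g_j\lambda^{-j}$ has summable coefficients in $\mathcal H$, and $g_j$ has no constant term for $j\ge2$. The loop $M$ is independent of $z$, is Hermitian for $|\lambda|=1$, and vanishes at $\lambda=\pm1$. Such an $M$ is determined by its coefficients $M_{-j}$, $j\ge2$, and the skew-Hermitian part $\mathsf a$ of $M_{-1}$.

We need $\zeta=G^{-1}(MG+DG)$ to have no powers below $\lambda^{-1}$. At the origin, the linearization of this condition in $(M_{-j},g_j)_{j\ge2}$ is $(M_{-j}+Dg_j)_{j\ge2}$. This is an isomorphism onto the corresponding space with one derivative fewer. Hence $M$ and $G$ are analytic functions of $(g_1,\mathsf a,t)$.

When $t=0$, taking constant terms is an algebra homomorphism which kills $DG$. If also $\mathsf a=0$, the constant term of the condition is an injective linear system for $M$, so $M=0$. Thus $M$ is linear in $(\mathsf a,t,\bar t)$ with analytic coefficients. Setting $\mathsf a=\mathsf b/L$, we find that $M$, $LM$ and $G$ are all analytic in $(g_1,\mathsf b,\mathsf p)$, and that $LM$ is small.

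The factor $e^{iM\arg z}$ is unitary and equals $I$ at $\lambda=\pm1$. So $\Psi(|z|^MG)$ is a single-valued harmonic map on $\mathcal N_t$. Its boundary values $\Psi(G)$ and $\Psi(e^{-LM}G)$ are analytic in $(g_1,\mathsf b,\mathsf p)$. By (4.2), (4.3) and Stokes' theorem, so are its normal derivatives and its energy.

*Boundary data.* Write $g_1=f_0+f_+(z)+f_-(w)$, and take $f_0$ skew-Hermitian. At the origin the linearized boundary values are $-2(c-c^*)$, with $c=f_0+f_+$ and $c=f_0-\mathsf b+f_-$ respectively. This is an isomorphism onto the space of boundary data, so we can solve analytically for $(g_1,\mathsf b)$. At $\mathsf p=0$ we have $M=0$, and the same formulas define harmonic maps on the two discs. ∎

### 4.3. Proof of Theorem 1.5

*Reduction.* Choose the coordinate discs so small that $u_0$ is nearly constant on them. Let $J$ be the Jacobi operator of $u_0$ on the normalization of $\Sigma_0$. Put $K=\chi\ker J$, where $\chi\ge0$ is a cutoff supported in the interior of $X$ and nonzero on each component. Let $\Pi U$ denote the $L^2$ pairings of $U$ with a basis of $K$.

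For $U\in H^2(X;\mathbb S)$ and $\kappa\in K$, consider
$$-\Delta_\xi U-|\nabla U|^2U=\kappa^\top\ \text{ in }X,\qquad \partial_\nu U=\mathcal D(U|_{\partial X},\mathsf p),\qquad\Pi U=\mathsf y.\tag{4.4}$$
Here $\top$ is projection to $T_U\mathbb S$, and $\mathcal D$ is the normal derivative from Lemma 4.2, with one parameter $\mathsf p$ for each node. The first equation is read as an identity of 2-forms, using a fixed area form for $\kappa$ and $\Pi$.

At $(U,\kappa,\xi,\mathsf p)=(u_0,0,0,0)$ the linearization is a transmission problem of index zero. Its kernel is given by
$$J\phi=\kappa,\qquad\Pi\phi=0\tag{4.5}$$
on the normalization. Pairing with $\ker J$ and using unique continuation gives $\kappa=0$ and then $\phi=0$. So (4.4) has a solution analytic in $(\mathsf y,\xi,\mathsf p)$.

For $\mathsf p=\mathsf p(t)$, extend $U$ harmonically over the necks, and let $f$ be its energy on $\Sigma_{\xi,t}$. As a function of the bounded variables
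$$(\mathsf y,\ \xi,\ L^{-1/2},\ \arg t),\tag{4.6}$$
$f$ is smooth and definable in $\mathbb R_{\rm an,exp}$.

*Comparison.* Drop the index $i$. Let $U$ have the parameters $(\Pi u,\xi_i,t_i)$, and put $\phi=u-U$. By Lemma 4.1 and the maximum principle on the necks, $\phi\to0$ uniformly. Put $\|\phi\|^2=\int|\nabla\phi|^2+\int_X|\phi|^2$. We claim that
$$\|\phi\|+|\kappa|\le C\eta.\tag{4.7}$$
On a slightly enlarged neck we have $|U-e|\le\omega$ with $\omega$ small, and $\Delta|U-e|^2\ge|\nabla U|^2$. So for $\varrho$ supported there,
$$\int|\nabla U|^2\varrho^2\le16\omega^2\int|\nabla\varrho|^2.\tag{4.8}$$
Subtract the equations for $u$ and $U$ and test with $\phi$. Since $u\cdot\phi=-U\cdot\phi=\frac12|\phi|^2$,
$$\int|\nabla\phi|^2=\tfrac12\int(|\nabla u|^2+|\nabla U|^2)|\phi|^2-\int H\cdot\phi\,dA_u-\int\kappa^\top\!\cdot\phi .$$
Use $|\nabla u|\le|\nabla U|+|\nabla\phi|$, (4.8), and the Sobolev inequality on the surface $u$. This gives
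$$\int|\nabla\phi|^2\le C\int_X|\phi|^2+C(\eta+|\kappa|)\|\phi\|.\tag{4.9}$$
Suppose (4.7) fails, and put $m=\|\phi\|+|\kappa|$. Then $(\phi,\kappa)/m$ subconverges away from the nodes to a finite-energy solution of (4.5), tangent to $\mathbb S$ along $u_0$. The punctures are removable, so the limit vanishes. This contradicts (4.9), and (4.7) follows.

Expanding the energy about $U$ gives
$$\operatorname{Area}(u)-f=\tfrac12\int\big(|\nabla\phi|^2-|\nabla U|^2|\phi|^2\big)+\int\kappa^\top\!\cdot\phi=O(\eta^2).$$

*The gradient.* By (4.4), $|\partial_{\mathsf y}f|\le C|\kappa|$. Derivatives of $f$ in the conformal structure are pairings with the Hopf differential of $U$. Since $u$ is conformal, this differential is bounded by $C|\nabla\phi|(|\nabla U|+|\nabla\phi|)$. Hence $|\partial_\xi f|\le C\eta$.

On a neck the Hopf differential is $h\,(dz/z)^2$ with $h$ holomorphic. The derivatives of $f$ in $L$ and $\arg t$ are bounded by $C|h_0|$, where $h_0$ is the constant Laurent coefficient. By (4.8) with a tent function, $U$ has energy at most $C/L$ on the middle third of the neck. Integrating $h$ over that third gives
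$$L|h_0|\le C\min\{L^{-1},\ \eta L^{-1/2}+\eta^2\}\le C\eta L^{-1/2}.$$
Thus $|\nabla f|\le C\eta$ in the variables (4.6). Apply (R6) to $f-A$, and use subadditivity of $\psi_l$ together with $\psi_l(C\eta^2)\le\eta$. ∎

## 5. Blow-ups of sheets relative to a minimal graph

We return to the setting of Section 3.4. Rescale normal coordinates on $\mathbb S$ by $1/\ell$, and put $\vartheta=\theta(\ell)/\ell$. In this section and the next, lengths are measured in these coordinates.

Let $\Omega$ be a smooth bounded domain in a plane $P$ through the origin, or a finite covering of one. A *$k$-sheet* over $\Omega$ is a piece $R$ lying within distance $\varepsilon$ of $\Omega$ whose projection is $k[\![\Omega]\!]$. Over a covering this is understood locally, with disjoint pieces above different lifts of a disc.

Conclusions hold over subdomains $\Omega'\Subset\Omega$. We assume $\ell,\vartheta\le\varepsilon$, with $\varepsilon$ small depending on the domains. By compactness, the density ratios of $R$ over $\Omega'$ are below $k+\frac12$. Likewise, any sub-piece of $R$ reaching over $\Omega'$ has positive degree, and so meets every fibre over $\Omega'$.

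Let $B$ be a minimal graph close to $P$, with Fermi coordinates $(x,y)$. In the Euclidean metric of these coordinates put $\mathsf t=|\vec R-e_1\wedge e_2|$. Let $\mathsf e$ be the integrand of true area minus the signed area of the projection to $B$. Since $B$ is minimal,
$$|\mathsf e-\tfrac12\mathsf t^2|\le C\varepsilon(\mathsf t^2+|y|^2).\tag{5.1}$$
In the rescaled metric $\|H\|_{L^2}\le C\vartheta$. Since $\delta/\ell\le\vartheta^2$, inequality (3.1) with $h=r\ell$ becomes
$$\text{decrease in mass}\le Cr\vartheta^2+C\ell(r\mathsf m+\mathsf k/r).\tag{5.2}$$

### 5.1. Centring

**Lemma 5.1.** *Suppose $|y|\le d$ on $R$, with $\vartheta\le d\le C\varepsilon$. Then over $\Omega'$, for some $\beta_1>0$,*
$$\int\mathsf t^2\le Cd^2,\qquad\int\mathsf t^3\le Cd^{2+\beta_1},\qquad\sup|y|\le C\Big(\vartheta+\int_{R}|y|\Big).$$

*Proof.* On $R$ we have $\Delta|y|^2\ge|\nabla y|^2-C|y|^2-2|H||y|$ weakly. This gives $\int|\nabla y|^2\le Cd^2$. Also $|y|^2+\vartheta^2$ is a subsolution with potential $C+|H|/\vartheta$, which is bounded in $L^2$. Moser iteration gives the third estimate.

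Take a cutoff $\zeta$ equal to $1$ on $\Omega'$, and consider
$$Y_t(x,y)=(x,(1-t\zeta(x))y).\tag{5.3}$$
Since $B$ is minimal, its Jacobian on $R$ is at most $1+C(|y|^2+|\nabla y|^2)$. Hence $\mathsf m+\mathsf k\le Cd^2$, while the mass decreases by at least $\int_{\Omega'}\mathsf e-Cd^2$. The first estimate follows from (5.1) and (5.2).

For the second, cover $\Omega'$ by discs of radius $r=d^{1-\epsilon}$ with bounded overlap. Apply (R4) over the tangent planes of $B$. Each excess satisfies $E\le C(r^{-2}\int\mathsf t^2+r^2)\le Cd^{2\epsilon}$, the integral being over an enlarged disc. Summing,
$$\int\mathsf t^3\le C\sum(E+r^2)^{1+\beta_0}r^2\le Cd^{2+2\epsilon\beta_0}+Cr^{2+2\beta_0}.$$
Choose $\epsilon$ small. ∎

**Lemma 5.2.** *Suppose $\sigma_k^R\le\sigma$ on a sub-piece of $R$ reaching over $\Omega'$, and put $a=\sigma+\vartheta$. There is a minimal graph $B$ such that, over $\Omega'$,*
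$$|y|+\sigma_k^R\le Ca\ \text{ on }R,\qquad|(R-k[\![B]\!])(\omega)|\le C(a^2+\vartheta)\|\omega\|_{C^2}\tag{5.4}$$
*for compactly supported 2-forms $\omega$.*

We call $B$ a *centred graph*. By interior elliptic estimates, two centred graphs differ on overlaps by at most $C(a^2+\vartheta)$ in each $C^m$ norm.

*Proof.* Start with any minimal $B$ with $|y|\le d$. Let $\bar y(x)$ be the signed average of $y$ over the fibre of $R$ at $x$. Expand the first variation along a normal field $\phi(x)$ to first order in $y$ and the tilt, and integrate by parts using $\partial R=0$. By Lemma 5.1,
$$\Big|\int\bar y\cdot\mathcal L\phi\Big|\le C(d^2+\vartheta)\|\phi\|_{C^1},$$
where $\mathcal L$ is the Jacobi operator of $B$. So on a smaller domain there is a Jacobi field $j$ with $\|\bar y-j\|_{L^1}\le C(d^2+\vartheta)$. By the implicit function theorem there is a minimal graph $B'$ over $B$ with height $j+O(d^2)$. The vertical homotopy formula gives the second inequality in (5.4) for $B'$, with $d$ in place of $a$.

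Take $K_\lambda$ from (R3), with $\lambda$ a small constant. Fibres over $K_\lambda$ have diameter at most $C\sigma$. Otherwise, letting $\lambda,\varepsilon\to0$, we find points $z,z'$ in one fibre with $\sigma^R_k(z)\ll|z-z'|$. The limit in $(z,|z-z'|)$ is then a cone with horizontal tangent planes, hence a horizontal plane. It cannot contain the limit of $z'$.

The mass above the complement of $K_\lambda$ is at most $Cd^2$. So the height $y'$ above $B'$ has $L^1$ norm at most $C(a+d^2)$. By Lemma 5.1, $\sup|y'|\le C(a+d^2)$.

The constant is polynomial in the reciprocal of the gap between the domains. Start from $B=P$ and iterate with gaps proportional to $2^{-n}$. The heights decay doubly exponentially until they fall below $\sqrt a$. Two further steps with fixed gaps give (5.4). The bound on $\sigma_k^R$ follows from the height bound and the degree of the projection. ∎

In the rest of this section $B$ is centred and $a$ is as in Lemma 5.2.

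### 5.2. Continuity of the separation

**Lemma 5.3.** *Let $R'$ have the same boundary as $R$, satisfy $|y|\le Ca$, and agree with $R$ except over $U\Subset\Omega'$. Let $E$ and $\tilde E$ be the integrals of $\mathsf t^2$ over $U$ for $R$ and $R'$. Then*
$$\int_R\mathsf e-\int_{R'}\mathsf e\le C\vartheta^2+C\ell(a^2+\tilde E).$$
*If $U$ is a disc of radius $r$, the left side is also at most $Cra^2+C(r+a)(E+\tilde E)$.*

*Proof.* Apply (5.3), with $\zeta=1$ on $U$, to both currents. They have the same image at $t=1$, so we obtain a path from $R$ to $R'$. It has $\mathsf m+\mathsf k\le C(a^2+\tilde E)$, and (5.2) gives the first bound.

For a disc with $r\ge a$, take $\zeta$ supported in the doubled disc. Then $\mathsf m+\mathsf k/r^2\le C(a^2+\tilde E)$, and we use (5.2) again. For $r<a$, the vertical homotopy fills $R-R'$ with volume at most $Ca(r^2+E+\tilde E)$, and we use Lemma 3.1(i). ∎

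Define $r_a$ by $ar_a^\beta=\varepsilon_1r_a$, where $\varepsilon_1$ is a small constant.

**Lemma 5.4.** *For each small disc $D_r\subset\Omega'$ with $r\ge r_a$ there is a fibre $\sum_{l=1}^k[\![c_l]\!]$ of $R$ over $D_r$ with the following properties. Over $D_r$, the support of $R$ lies within $Car^\beta$ of $\bigcup_l\{y=c_l\}$. The tuples belonging to $D_{r'}\subset D_r$ differ by at most $Car^\beta$.*

*Proof.* Let $E(r)$ be the integral of $\mathsf t^2$ over $D_r$. We claim that, as long as $E(r)\le r^2$,
$$E(r)\le CrE'(r)+Cra^2 .$$
This is trivial if $E'(r)\ge r$. Otherwise the slice over $\partial D_r$ has length at most $2\pi kr+CE'(r)$. Decompose it into closed curves. The squares of the oscillations of $y$ along them sum to at most $CrE'(r)$. Cone each curve off from the point above the centre at the height of one of its points. This competitor has $\tilde E\le CrE'(r)$, so the claim follows from Lemma 5.3 and (5.1).

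For small $\beta$, integration gives $E(r)\le Ca^2r^{2\beta}\le r^2$ for $r\ge r_a$. Apply (R3) on $D_{4r}$ with $\lambda=Ka^2r^{2\beta-2}$, choosing first $K$ large and then $\varepsilon_1$ small. The good fibres differ by at most $Car^\beta$. The good sets of $D_r$ and of any disc of half the radius inside it intersect. Summing over dyadic radii compares the tuples of nested discs.

Finally, a ball of radius $r_a$ centred on $\operatorname{spt}R$ has more mass than lies above the corresponding bad set. It therefore meets a good fibre. ∎

Suppose now that $a\ll1$. For $z\in\operatorname{spt}R$ over $D_r$, let $d_j(z)$ be the $j$-th smallest of the numbers $|y(z)-c_l|$. If $ar^\beta\ll t\lesssim a$, the lemma shows that the limit of $R$ in $(z,t)$ is the sum of the horizontal planes at heights $\lim(c_l-y(z))/t$. By (3.3) and (U1), with uniform constants,
$$\sigma_j^R(z)+ar^\beta\simeq d_j(z)+ar^\beta\qquad(j\le k).\tag{5.5}$$
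Consequently
$$\sigma_j^R(z')\le C(\sigma_j^R(z)+ar^\beta)\tag{5.6}$$
if $z'\in Z(z,r)$, and also if $j=k$ and $|z-z'|\le r$. For $r<r_a$, (5.6) follows from (3.4).

### 5.3. Blow-ups and a Liouville theorem

**Lemma 5.5.** *Let $\Omega$ be the plane or a finite covering of the punctured plane. Suppose $\ell\ll1$ and $\vartheta\ll b\ll1$. Suppose that over each compact part of $\Omega$, $R$ is a $k$-sheet converging to the plane, with $\sigma^R_k\lesssim b$.*

*Then, in the coordinates $(x,y/b)$, the support of $R$ converges to the graph of an average-free $k$-valued map $w$ which minimizes Dirichlet energy on compact subsets of $\Omega$. At a point converging to $(x,y)$, the limit of $\sigma_j^R/b$ is uniformly comparable to the $j$-th smallest of the numbers $|y-w_l(x)|$.*

*Proof.* Centred graphs for different compact sets differ by $o(b)$, so we may fix one. Apply (R3) with $\lambda=b^{1/2}$. We get a map $f$ with $|f|\le Cb$ and $\int|Df|^2\le Cb^2$, whose graph differs from $R$ by mass $O(b^{3/2})$. Let $w$ be the $L^2$ limit of $f/b$. It is average-free by (5.4). Lemma 5.4 and (5.5) give the statements on supports and on $\sigma_j^R$. By (5.1) and lower semicontinuity,
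$$\tfrac12\int_U|Dw|^2\le\lim b^{-2}\int_U\mathsf e .$$

Let $w'$ agree with $w$ outside a compact subset of $U$. By slicing, we may choose $\partial U$ so that $f/b$ is bounded in $W^{1,2}(\partial U)$ and converges uniformly there. We may also arrange that the slices of $R$ and of the graph differ by length $O(b^{3/2})$. Their difference bounds a current of mass $O(b^3)$.

Lipschitz approximation and interpolation in a collar [DS1, DS2] give, for any $\epsilon>0$, a Lipschitz map $f'$ with
$$f'=f\text{ on }\partial U,\qquad|f'|\le Cb,\qquad\int_U|Df'|^2\le b^2\Big(\int_U|Dw'|^2+\epsilon\Big).$$
In two dimensions the excess of a graph is at most half its Dirichlet integral. Lemma 5.3 now gives $\lim b^{-2}\int_U\mathsf e\le\frac12\int_U|Dw'|^2+\epsilon$. So $w$ is minimizing. ∎

**Lemma 5.6.** *Let $w\not\equiv0$ be an average-free $k$-valued minimizer on the $n$-fold covering of the punctured plane, where $nk\le Q$. Suppose*
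$$|w(x)|\le C\max(|x|^{\gamma_1},|x|^{\gamma_2}).$$
*Suppose also that $[\gamma_1,\gamma_2]$ contains at most one resonant number, and lies in $[-\beta,\beta]$ if it contains $0$. Then $w$ is homogeneous of a resonant degree in $[\gamma_1,\gamma_2]$, and distinct sheets of $w$ never meet.*

*Proof.* If $w$ is homogeneous, its singular set is dilation invariant, hence empty by (R5). Each sheet closes up after at most $Q$ turns, so the degree is resonant.

Use cylindrical coordinates $(t,\omega)$ with $t=\log|x|$. By inner variations, $c=\int(|w_t|^2-|w_\omega|^2)\,d\omega$ is constant. By outer variations, $h(t)=\int|w|^2d\omega$ satisfies $h''=4\int|w_t|^2d\omega-2c$.

If $\gamma_1>0$ or $\gamma_2<0$, then $w$ decays at one end, so $c=0$. By Cauchy–Schwarz, $h'/2h$ is nondecreasing, and is constant only if $w$ is homogeneous. Its limits at $\pm\infty$ lie in $[\gamma_1,\gamma_2]$. They are degrees of homogeneous limits of normalized translates of $w$, so they are resonant and hence equal.

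In the remaining case put $\Theta(T)=\int_{|t|<T}|w_\omega|^2$. Choose $\omega_0$ so that the curve $w(\cdot,\omega_0)$ has at most the average energy. For $0<\lambda\le1$, use as a competitor this curve, compressed to $|t|\le T-\lambda$ and interpolated to $w(\pm T,\cdot)$ in the two collars. This gives
$$\Theta\le C\lambda^{-1}\Theta'+\frac{2\lambda}T(\Theta+2Tc).$$
Since $\Theta\le Ce^{2\beta T}$ with $\beta$ small, the choice $\lambda=1$ shows that $\Theta$ is bounded. Letting $T\to\infty$ along a sequence with $\Theta'\to0$, and then $\lambda\to0$, gives $\Theta\equiv0$.

Thus $w$ is a minimizing curve of constant speed $v$. Averaging over permutations and using that $w$ is average-free,
$$4T^2v^2=\mathcal G(w(T),w(-T))^2\le|w(T)|^2+|w(-T)|^2\le2(Tv+|w(0)|)^2 .$$
Hence $v=0$. ∎

## 6. Unique continuation for sheet separation

Let $\Omega$ be a covering, of degree at most $Q$, of $\{0<|x|<1\}$ or, if $\ell\ll1$, of $\{|x|>1\}$. Put $s=|\log|x||$. Let $R$ be a $k$-sheet, at the local scale $\ell|x|$, over each compact part of $\Omega$. Assume that its limit lies within $C_0|x|e^{-cs}$ of $P$, where $0<c\le1$. For $b>0$ define
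$$\mathsf a(t)=\sup_T\ \lim\ b^{-1}\sup\{\sigma_k^R:t\le s\le T\}.\tag{6.1}$$

**Proposition 6.1.** *Suppose $\vartheta\ll b\lesssim1$ and $e^{\gamma t}\mathsf a(t)$ is bounded for every $\gamma$. Then $\mathsf a(t)=0$ for large $t$. If $b\ll1$, this holds for all $t>s_0(N,Q,C_0,c)$.*

*Proof.* Fix a large constant $\tau$, and put $\Lambda=\tau e^s$ and $\kappa=e^{-cs}$. Exponents $C$ below do not depend on $\tau$ or on the large constant $C_1$. We omit terms which are $o(b)$ in linear estimates or $o(b^2)$ in quadratic ones. This covers all terms containing $\vartheta$.

Patch centred graphs at scale $|x|$ by a partition of unity. For $s\ge s_0$ this gives a graph with scale-invariant $C^{6,1/2}$ norm at most $C_0'\kappa$. Say that $(\tau,t)$ is *good* if, over each compact part of $\{s>t\}$, there is a graph such that:

- its scale-invariant $C^{6,1/2}$ norm is at most $2C_0'\kappa$;
- its distance from $R$, and the $C^5$ norm of its mean curvature, are at most $\Lambda^{-C_1}$.

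We claim that if $(\tau,t)$ is good and $t\ge s_0$, then
$$\mathsf a(s)\le\Lambda(s)^Ce^{-\tau(s-t)/2}\,\mathsf a(t)\qquad(s\ge t).\tag{6.2}$$

*Step 1: a base at scale $1/\tau$.* Cover $\{t+1/\tau\le s\le T\}$ by discs $D_\nu$ of radius $|x|/(100\tau)$ with bounded overlap. Let $a_\nu\le C\Lambda^{-C_1}$ be the supremum of $\sigma_k^R$ over $10D_\nu$. Patch the centred graphs of these discs to a graph $B$. By Schauder estimates, $B$ differs from the given graph by at most $\Lambda^{C-C_1}$ in $C^{6,1/2}$.

Let $a$ denote the largest of the $a_{\nu'}$ for discs near $D_\nu$. By Lemmas 5.1 and 5.2, over $D_\nu$ we have
$$|y|\le Ca,\qquad|H_B|+|\nabla H_B|+\int\mathsf t^2\le\Lambda^Ca^2,\qquad\int\mathsf t^3\le\Lambda^Ca^{2+\beta_1}.\tag{6.3}$$
Conversely, $a_\nu^2\le\Lambda^C(\int|y|^2+a^4)$, with the integral taken over the nearby discs.

*Step 2: a weighted identity.* Change the metric of $B$ conformally so that $|\nabla s|=1$. Then $|\nabla^2s|\le C\kappa$. Where $\mathsf t<\frac12$, let $p$ be the slope of the tangent plane of $R$ over $B$. The quadratic part of $\mathsf e$ is
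$$\tfrac12|p|^2+O(\kappa)(|y||p|+|y|^2),$$
and the derivatives of its lower-order coefficients are also $O(\kappa)$.

Put $\chi(s)=s+e^{-cs/2}$, $\mu=\tau\chi'$ and $\mathsf W=e^{2\tau\chi}$. Let $\langle\cdot\rangle$ denote the integral over $R\cap\{\mathsf t<\frac12\}$ against $\mathsf W$ and the pulled-back area form of $B$. We include a cutoff in layers of width $C/\tau$ at the two ends.

Apply the first variation formula to $\mu\mathsf W\,y\,\partial_y$ and to $\mathsf W\nabla s$. These fields preserve the projected current, so only $\mathsf e$ varies. Also apply $\partial R=0$ to the form $g\mathsf W|y|^2\,{*ds}$, for a function $g(s)$. We obtain
$$\begin{aligned}\langle\mu|p|^2+(2\mu^2+\mu')\,y\cdot p_s\rangle&=O(\mathcal K)+O(\mathcal E),\\ \langle\mu|p|^2-2\mu|p_s|^2\rangle&=O(\mathcal K)+O(\mathcal E),\\ \langle2g\,y\cdot p_s+(g'+2\mu g+O(\kappa g))|y|^2\rangle&=O(\mathcal E).\end{aligned}$$
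Here $\mathcal K=\langle\kappa(|p|^2+\tau^2|y|^2)\rangle$. The term $\mathcal E$ collects the cubic terms, the region $\mathsf t\ge\frac12$, the terms containing $H_B$, and the derivatives of the cutoff. The mean curvature of $R$ is normal to $R$, so it contributes only $O(\vartheta b)$. By (6.3),
$$\mathcal E\le\sum\mathsf W\Lambda^Ca_\nu^{2+\beta_1}+{\sum}'\,\mathsf W\Lambda^Ca_\nu^2,$$
where $\sum'$ runs over the end layers.

Subtract the second identity from the first, complete the square, and use the third with $g=-\mu^2+\mu'/2$. The result is
$$\big\langle2\mu|p_s+\mu y|^2+(\mu\mu'-\tfrac12\mu'')|y|^2\big\rangle\le C\mathcal K+C\mathcal E .$$
The field $\kappa\mathsf W\,y\,\partial_y$ gives $\mathcal K\le C\tau^2\langle\kappa|y|^2\rangle+C\mathcal E$. Moreover $\mu''<0$ and $\mu\mu'\ge c'\tau^2\kappa^{1/2}$. So for $s_0$ large, independently of $\tau$, we can absorb $\mathcal K$. By the last estimate of Step 1,
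$$\sum\mathsf W\Lambda^{-C}a_\nu^2\le\sum\mathsf W\Lambda^Ca_\nu^{2+\beta_1}+{\sum}'\,\mathsf W\Lambda^Ca_\nu^2 .$$
For $C_1$ large, the first sum on the right is absorbed. Divide by $b^2$, take the limit in $i$, and let $T\to\infty$. The far layer disappears by the decay hypothesis. Since $\chi'\ge\frac12$, this proves (6.2).

*Step 3: conclusion.* If $b\ll1$, then $(\tau,s_0)$ is good for every $\tau$. Let $\tau\to\infty$ in (6.2).

If $b\simeq1$, the decay hypothesis makes $(e^{t_0},t_0)$ good for large $t_0$. Put $\tau_n=2^ne^{t_0}$ and $t_{n+1}=t_n+\tau_n^{-1/2}$. For large $t_0$, the factor $e^{-\sqrt{\tau_n}/4}$ is smaller than any fixed negative power of $\tau_ne^{t_n}$. Hence (6.2) and (6.3) show that the graph of Step 1 makes $(\tau_{n+1},t_{n+1})$ good. The changes $\Lambda^{C-C_1}$ in the graphs are summable, so the bound $2C_0'\kappa$ persists. The $t_n$ have a finite limit, beyond which $\mathsf a\le C\tau_n^{-C_1}$ for every $n$. ∎

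## 7. Scales at which sheets merge

Lengths are again unscaled. Put
$$s_k(x,r)=\min(\sigma_k(x),r)+\theta(r).$$
A window $(x,r)$ is *$k$-regular* if there is a constant $c>0$ such that
$$s_k(\cdot,r')\simeq s_k(x,r')\ \text{ on }Z(x,cr')\qquad\text{for all }r'\le r.$$
This is automatic if $\theta(r)\gtrsim r$. If $s_k(x,r)\gg\theta(r)$, it suffices to check $r'=r$.

For a nonempty finite set $F\subset\operatorname{spt}S$, put $\rho(x)=\min(1,\operatorname{dist}(x,F))$.

**Theorem 7.1.** *There is a set $F$ of bounded cardinality such that $(x,\rho(x))$ is $k$-regular for all $k$ and all $x\in\operatorname{spt}S\setminus F$.*

### 7.1. Local analysis

**Lemma 7.2.** *Suppose $\theta(r)\ll r$ and $(x,r)$ is $j$-regular for all $j>q$. There are a $k$-piece $R$ at $(x,r)$, a number $b\gg\theta(r)$ and a set $Z=Z(x,cr)$ with the following properties. The set $Z$ has distance $\gtrsim b$ from $\operatorname{spt}S\setminus\operatorname{spt}R$, we have $\sigma_k^R\lesssim b$ on $Z$, and either*

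*(i) $k\le q$ and $s_j(\cdot,r)\simeq b$ on $Z$ for $k<j\le q+1$; or*

*(ii) $k>q$ and $\sigma_k^R\lesssim\theta(r)$ on $Z$.*

*In particular $\sigma_j\simeq\sigma_j^R$ on $Z$ for $j\le k$. The window is $q$-regular unless $k=q$ and $\sup_Z\sigma_q\gg\theta(r)$.*

*Proof.* Start with $R=S$, $b=r$, and $k$ the limiting density at $0$. If $k\le q$, then (i) holds.

Suppose $k>q$. Then $\sigma_k(x)\ll r$, and by regularity $\sigma_k\ll r$ on $Z$. So points of density $k$ are not isolated in the limit of $R$, and its tangent cone is a plane by (R2). After decreasing $c$, $R$ is a $k$-sheet. By Lemma 5.2 its height is $\lesssim s_k(x,r)$. If $s_k(x,r)\lesssim\theta(r)$, then (ii) holds.

Otherwise, (5.5) shows that the fibres near $x$ have diameter $\simeq s_k(x,r)$. By Lemma 5.4, over a smaller disc $R$ splits into two pieces at distance $\gtrsim s_k(x,r)$. Replace $R$ by the one containing $x$, replace $b$ by $s_k(x,r)$, and repeat. The multiplicity drops each time, so we reach (i) or (ii).

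If $k<q$, regularity follows from (i). If $k\ge q$ and $\sigma_k^R\lesssim\theta(r)$ on $Z$, then $R$ is a sheet as above. Regularity then follows from (5.6), because $\theta(r)(r'/r)^\beta=\theta(r')$. ∎

Now let $R$ be a $q$-piece. We work in a ball where its density ratios are below $q+\frac12$, and we define regularity using $\sigma_q^R$. Put
$$a(z,t)=\theta(t)+\sup\{\sigma_q^R(z'):z'\in\operatorname{spt}R\cap\mathbf B_t(z)\}.$$
The *order* of $(z,t)$ is the infimum of those $\gamma>0$ for which $\lambda^{-\gamma}\lim a(z,\lambda t)/a(z,t)$ is unbounded as $\lambda\downarrow0$.

**Lemma 7.3.** *If $(x,r)$ has finite order, there are $c>0$ and a set $F$ of bounded cardinality such that $(z,\operatorname{dist}(z,F))$ is $q$-regular for all $z\in\operatorname{spt}R\cap\mathbf B_{cr}(x)\setminus F$.*

*Proof.* As in Lemma 7.2, if $a(z,t)\lesssim\theta(t)$ then $(z',t)$ is regular for $|z'-z|\le t/2$. Call such a window $(z,t)$ *thin*. We may assume $(x,r)$ is not thin and $\theta(r)\ll r$. We first make two observations.

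**(A)** Suppose $t\ll r$ and $b=a(z,t)\gg\theta(t)$. Suppose that for all constants $\lambda>0$,
$$\lim a(z,\lambda t)/b\le C\max(\lambda^{\gamma_1},\lambda^{\gamma_2}),$$
where $\gamma_1>0$ and $[\gamma_1,\gamma_2]$ contains at most one resonant number. Then it contains one, say $\alpha$. Moreover the left side is comparable to $\lambda^\alpha$, and $\sigma_q^R(z')\simeq b$ whenever $|z'-z|\simeq t$.

Indeed, $b\gg t$ is impossible by (3.4). If $b\simeq t$, the limit has density $q$ at $0$. It is therefore a cone, and is not a plane, so $\alpha=1$. If $b\ll t$, the limit is a plane of multiplicity $q$, and Lemmas 5.5 and 5.6 apply.

**(B)** Let $\gamma>0$ be non-resonant and different from $\beta$, and put $h(t)=t^{-\gamma}a(z,t)$. Then
$$h(t)\le C(h(t')+h(t''))\qquad(t'\le t\le t''\le r).$$

Otherwise let $t$ nearly maximize $h$ on $[t',t'']$. Since $a$ is monotone, $t\ll t''$, and $h(\lambda t)\le2h(t)$ for every constant $\lambda>0$. Since $\gamma\ne\beta$, this forces $a(z,t)\gg\theta(t)$. This contradicts (A).

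Let $\nu$ be the order. We induct on the integer part of $2\nu/\beta$.

*The case $\nu<\beta$.* For $z,z'\in\mathbf B_{\lambda r}(x)$ with $\lambda$ small,
$$\sigma_q^R(z')\le C(\sigma_q^R(z)+\lambda^\beta a(x,r)).$$
This follows from (5.6) if $a(x,r)\ll r$, and from (3.4) otherwise. So $\nu<\beta$ forces $\sigma_q^R\simeq a(x,r)$ near $x$, and $F=\{x\}$ works.

*The case $\nu\ge\beta$.* Choose $\gamma_1\in(\nu-\beta,\nu-\beta/2)$ and $\gamma_2\in(\nu,\nu+\beta)$, both non-resonant and different from $\beta$. Put $h_j(z,t)=t^{-\gamma_j}a(z,t)$. Define $r_0$ by $\theta(r_0)=r_0$.

Let $|z-x|\ll r$, and let $t(z)$ minimize $h_1(z,\cdot)$ on $[r_0,r/2]$ up to a factor $2$. Since $\gamma_1<\nu$, we have $t(z)\ll r$. By (B), $h_1(z,\cdot)$ is increasing up to a constant factor on $[t(z),r/2]$. Since $\gamma_2>\nu$, (B) also shows that $h_2(z,\cdot)$ is decreasing up to a constant factor at scales $\ll r$. So for $t(z)\ll t\ll r$, either $(z,t)$ is thin or (A) applies. In both cases
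$$(z',|z'-z|)\text{ is regular whenever }t(z)\ll|z'-z|\ll r.\tag{7.1}$$

Choose $t_*$ with $t(x)\ll t_*\ll r$. If $(x,t_*)$ is thin, then $F=\{x\}$ works by (U1). Otherwise let $(z,t_1)$ minimize $h_1$, up to a factor $2$, over $z\in\operatorname{spt}R\cap\mathbf B_{t_*}(x)$ and $t_1\in[r_0,r/2]$.

By (A) at $(x,t_*)$, the minimum is $\ll h_1(x,t_*)$. The monotonicity properties above exclude $t_1\gtrsim t_*$, and the last assertion of (A) excludes $|z-x|\simeq t_*$. Thus $t_1+|z-x|\ll t_*$.

By (7.1) and (U1), only a ball $\mathbf B_{Kt_1}(z)$ remains to be treated, with $K$ a constant. If $t_1\simeq r_0$ there is nothing to prove. Otherwise, for $z'$ in this ball, minimality gives
$$a(z',\lambda t_1)\ge\tfrac12\lambda^{\gamma_1}a(z,t_1)\gtrsim\lambda^{\gamma_1}a(z',t_1).$$
So $(z',t_1)$ has order at most $\gamma_1$. Apply the induction hypothesis at each $z'$, and take a finite subcover. ∎

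### 7.2. Necks and chains

Fix $F$, and write $s_k(x)=s_k(x,\rho(x))$. We encode $S$ by a graph.

A *vertex of level $j$* is a component of $\operatorname{spt}S\cap\{2^{-j-2}<\rho<2^{-j+2}\}$ which meets $\{|\log_2\rho+j|\le\frac12\}$. Vertices of levels $j$ and $j+1$ are *adjacent* if they share a point with $\rho=2^{-j-1/2}$. By the mass bounds, each level has boundedly many vertices. For a vertex $V$ put $s_k(V)=\sup_Vs_k$.

A *galaxy* is the set of vertices at bounded graph distance from a given one. Each galaxy belongs to one window $(f,r)$ with $f\in F$.

Call $(f,r)$ *exceptional* if one of the following holds:

- $r\simeq1$, or $r\simeq\theta(r)$;
- some point of $F$ has distance $\simeq r$ from $f$;
- the limit in $(f,r)$ is not a cone with vertex $0$.

There are finitely many exceptional windows, since in the last case the density ratio about $f$ changes by at least $1$. We shall declare finitely many further windows exceptional as we go.

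Between consecutive exceptional windows $(f,r')$ and $(f,r'')$ lies a *neck* $\{Kr'\le|x-f|\le r''/K\}$, with $K$ a large constant. In a neck each vertex is close to a planar annulus, onto which it projects with a positive integer degree. This degree is the sum of the degrees of its intersections with its neighbours on the next level, and likewise on the previous level. Decompose this integer flow into paths. We obtain at most $Q$ *chains* of vertices crossing the neck, which together contain all its vertices.

Suppose all windows $(x,\rho(x))$ are $j$-regular for $j>k$. Call a vertex *$k$-tight* if $s_k\le\epsilon s_{k+1}$ on it, where $\epsilon$ is a small constant. Apply Lemma 7.2 with $q=k$, and (U1). They show that the points of $\operatorname{spt}S$ within $\sqrt\epsilon\,s_{k+1}$ of a tight vertex form locally a $k$-sheet $R$, with $\sigma_j^R\simeq\sigma_j$ on the vertex for $j\le k$.

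Two such local sheets which meet coincide on their overlap, because their intersection is a sub-piece and so meets every fibre. Hence a tight vertex close to a planar annulus determines a $k$-sheet over a connected covering of that annulus, of degree at most $Q/k$.

Consider a galaxy in the window $(f,r)$. We say $s_k$ is *thin* on it if $s_k\lesssim\theta(r)$. We say $s_k$ is *homogeneous* on it if there are $b\gg\theta(r)$ and a resonant $\alpha$ with the following property. For each $j\le k$, the function
$$\lim\frac{s_j}{b\,(\rho/r)^\alpha}$$
is either identically zero on the galaxy or lies between two positive constants, and the latter holds for $j=k$.

**Proposition 7.4.** *Suppose all windows $(x,\rho(x))$ are $j$-regular for $j>q$. After finitely many windows are added to the exceptional ones, the following hold for $q\le k\le Q+1$.*

*(a) $s_k(V)\simeq s_k(V')$ for adjacent vertices.*

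*(b) Along each chain of each neck, $s_k$ is either thin on all galaxies in non-exceptional windows or homogeneous on all of them.*

*Proof.* For $k=Q+1$ we have $s_k=\rho+\theta(\rho)$, and the claims follow from (R2) and (3.3). Assume them for $k+1$.

*Step 1: a Liouville property.* Consider a galaxy in a non-exceptional window $(f,r)$, containing a vertex with $s_k(V)=b\gg\theta(r)$. Suppose that on one vertex of each level,
$$\lim s_k/b\le C\max\big((\rho/r)^{\gamma_1},(\rho/r)^{\gamma_2}\big),$$
with $[\gamma_1,\gamma_2]$ as in Lemma 5.6. Then $s_k$ is homogeneous, with $\alpha\in[\gamma_1,\gamma_2]$.

Indeed, $s_{k+1}$ is not thin, so it is homogeneous. If $s_k\simeq s_{k+1}$ we are done. Otherwise every vertex is tight, and we obtain a $k$-sheet over a covering of the punctured plane. Lemma 5.2 extends the bound to the whole sheet. Lemmas 5.5 and 5.6 give a homogeneous blow-up whose distinct sheets are disjoint. The galaxy converges into one component of its graph, which proves the claim.

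For $k>q$, (a) follows from regularity and (U2). Steps 2 and 3 prove (a) for $k=q$.

*Step 2: propagation of smallness.* Suppose that on a galaxy $s_q\lesssim b$, where $b\gg\theta(\rho)$, and that $s_q\simeq b$ somewhere on it. Then there is no set $Z(x,c\rho(x))$ in the galaxy on which $s_q\ll b$.

Let $G$ be the set of points having such a neighbourhood. By (U2) and connectedness, it suffices to find for each $x$ a set $Z(x,c\rho(x))$ which is contained in $G$ or disjoint from it. By regularity, $s_{q+1}\gtrsim b$ on the galaxy, so case (i) of Lemma 7.2 holds at $x$. If the multiplicity is below $q$, or the limit of $R$ has a non-planar tangent cone, then a neighbourhood of $x$ misses $G$. Otherwise $R$ is a $q$-sheet. Suppose it contains a point $x'\in G$ close to $x$. By Lemma 5.2, $\sigma_q^R\ll b$ on $R$ near $x'$.

If $b\ll\rho$, the limit of $R$ is a smooth disc with multiplicity $q$. Proposition 6.1 applies about $x'$ with constants independent of $x'$. It gives $s_q\ll b$ on a ball of uniform size.

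If $b\simeq\rho$, the regular set of the limit of $R$ has a component of multiplicity $q$. By (R1) this component has no boundary, so it carries almost all the mass. By the lower mass bound, the remainder vanishes near the centre. Again a neighbourhood of $x$ lies in $G$.

*Step 3: proof of (a).* An *end* of an exceptional window $(f,r)$ is a point of the limit of $F$, or the point at infinity if $r\ll1$. By (R2), the limit approaches a cone at a power rate at each end.

Consider the $q$-sheets formed by tight vertices over coverings of punctured neighbourhoods of ends. Distinct ones are disjoint, so there are finitely many, up to shrinking the neighbourhoods. For each there is, up to $\simeq$, at most one $b$ for which (6.1) is finite and positive for all large $t$. If this $b$ is $\gg\theta(r)$, Proposition 6.1 shows that (6.1) has a finite exponential rate of decay. Fix a non-resonant $\gamma>1$ larger than all these rates, and larger than the Lipschitz constant of $\log_2s_{q+1}$ on the graph.

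Suppose $V,V'$ are adjacent and $s_q(V')\gg s_q(V)$. Let $d$ be the graph distance. Let $Y$ maximize $s_q(Y)2^{-\gamma d(Y,V)}$, and put $b=s_q(Y)$. Let $Y_n$ be the $n$-th vertex on a shortest path from $Y$ to $V$. Then
$$s_q(Y')\le b\,2^{\gamma d(Y',Y)}\ \text{ for all }Y',\qquad s_q(Y_n)\le b\,2^{-\gamma n}.\tag{7.2}$$
If $d(Y,V)$ is bounded, then $s_q(V)\ll b$, contradicting Step 2. So $(Y_n)$ is an infinite path in the galaxy of $Y$. Since $\gamma>\beta$, (7.2) gives $b\gg\theta(\rho)$ there.

If the window of $Y$ is not exceptional, the path tends to $0$ or to infinity in it. Then (7.2) gives the hypothesis of Step 1 with $\gamma_1=\gamma_2=\pm\gamma$. This is impossible, because $\gamma$ is not resonant.

If the window is exceptional, the path tends to one of its ends. Its vertices are eventually tight, so they determine one of the sheets above. For that sheet, (6.1) is positive by Step 2, and is $O(e^{-\gamma t})$ by (7.2) and Lemma 5.2. This contradicts the choice of $\gamma$.

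*Step 4: proof of (b).* Let $(V_j)$ be a chain, indexed by level. Let $\Gamma=\frac1{Q!}\mathbb Z\pm\beta/2$, and for $\gamma\in\Gamma$ put $h_\gamma(j)=2^{\gamma j}s_k(V_j)$. We claim
$$h_\gamma(j)\le C(h_\gamma(j')+h_\gamma(j''))\qquad(j'\le j\le j'').$$
Otherwise, by (a), the maximum on $[j',j'']$ is attained at unbounded distance from both ends. There $s_k$ is not thin, since $\gamma\ne\beta$. This contradicts Step 1.

So $h_\gamma$ is monotone, up to a constant factor, on each side of a minimum point. By (a), it is monotone on the whole chain when $|\gamma|$ is large. For the finitely many other $\gamma$, declare the window of a minimum point exceptional.

On each new neck and each chain there are now consecutive $\gamma_1<\gamma_2$ in $\Gamma$ such that $h_{\gamma_1}$ is decreasing and $h_{\gamma_2}$ is increasing, up to constant factors. This is the growth bound of Step 1. If $\beta\in(\gamma_1,\gamma_2)$, the interval contains no resonant number, so $s_k$ is thin throughout. Otherwise $s_k/\theta(\rho)\ge1$ decays exponentially in one direction along the chain. It is then unbounded in every non-exceptional window, and Step 1 shows that $s_k$ is homogeneous throughout. ∎

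### 7.3. Proof of Theorem 7.1

Regularity for $k>Q$ holds for any $F$, and regularity is preserved when $F$ is enlarged. Suppose it holds for all $k>q$, and apply Proposition 7.4.

In a non-exceptional window, $(x,\rho(x))$ is $q$-regular. This follows from the definition if $s_q$ is homogeneous, and from Lemma 7.2 if it is thin. By (U1), it remains to treat points lying boundedly many levels from an exceptional window.

At such a point $x$, Lemma 7.2 leaves only the case of a $q$-piece $R$ on which $s_q$ is not thin. Put $b=s_q(V)$ for a vertex $V\ni x$. By Proposition 7.4(a), Step 2 applies to its galaxy.

The window $(x,c\rho(x))$ has finite order for $R$. If the tangent cone of the limit is not a plane, the order is $1$. If it is a plane, infinite order would give $s_q\ll b$ near $x$, by (R2) and Proposition 6.1. This contradicts Step 2.

Lemma 7.3 now supplies boundedly many new points which make a neighbourhood $Z(x,c_x\rho(x))$ $q$-regular. By (U2), finitely many such neighbourhoods suffice. Adding these points to $F$ completes the downward induction. ∎

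## 8. Approximation by surfaces of bounded genus

*Proof of Theorem 1.4.* Take $F$ from Theorem 7.1, so that Proposition 7.4 holds for every $k$. Fix $1<p<2/(2-\beta)$, and put $r_1=\delta^{p/(4-2p)}$. Then
$$\theta(r_1)\ll r_1,\qquad r_1^2\le\delta,\qquad r_1^{2-p}=\delta^{p/2}.$$
Declare the windows $(f,r_1)$ exceptional. Apart from boundedly many balls of radius $\simeq r_1$, the support of $S$ is covered by finitely many necks and finitely many *cells*. A cell is the part of an exceptional window between its adjoining necks, enlarged to overlap each of them in an annulus.

*Necks.* By Proposition 7.4(b) and (U1), there is a constant $K_0$ with $s_k\le K_0\theta(\rho)$ along every chain on which $s_k$ is thin. Shorten the necks by a bounded number of levels, enlarging the cells accordingly. We then have $s_k\ge K_0\theta(\rho)/\epsilon$ along all other chains. So each vertex is $k$-tight, where $k$ is the largest thin index on its chain.

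Thus $S$ is a disjoint union of sheets running along the neck, each of height $\lesssim\theta(\rho)$ by Lemma 5.2. Patch their centred graphs over successive annuli. This gives boundedly many smooth annuli with multiplicities.

*Cells.* At a point of a cell, let $k$ be the largest index with $s_k\lesssim\theta(\rho)$. It is constant on galaxies, and $s_{k+1}\gg\theta(\rho)$. So again $S$ is locally a disjoint union of sheets of height $\lesssim\theta(\rho)$. The limit of $S$ is smooth in the cell, by regularity and the first step in the proof of Lemma 7.2. Patching centred graphs gives a smooth surface with multiplicities. It is a graph over a finite covering of a compact part of the limit, so it has bounded topology.

In both cases, overlapping minimal graphs differ by $O(\theta(\rho))$ in scaled $C^m$ norms. Hence the patched surfaces satisfy
$$|H|\lesssim\theta(\rho)/\rho^2 .\tag{8.1}$$

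*Joining.* On an overlap, each sheet of the neck is contained in a sheet of the cell. So each neck annulus is a normal graph of size $O(\theta(\rho))$ over a covering of an annular end of the cell surface. Cut this graph off to zero. This preserves (8.1).

Replace each surface of multiplicity $k$ by $k$ copies. Over an annular end of multiplicity $k$, we now have the trivial covering on the cell side and another covering of degree $k$ on the neck side. Join them by a branched covering of an intermediate annulus, with at most $k$ simple branch points. This does not change the current.

At radius $\simeq r_1$ the remaining boundary curves are smoothly close to multiply covered round circles. Flatten the annuli there and close them by branched discs. These caps have area $\lesssim r_1^2$ and $|H|\lesssim1/r_1$.

We obtain a branched immersion $u$ of a closed oriented surface, with bounded genus and boundedly many components.

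*Estimates.* Level $j$ carries area $\lesssim4^{-j}$. By (8.1) and the choice of $p$,
$$\int|H_u|^p\lesssim\sum_j\big(\sqrt\delta\,2^{(2-\beta)j}\big)^p4^{-j}+r_1^{2-p}\lesssim\delta^{p/2}.$$
Away from the caps, project each sheet of $S$ normally to its approximating surface. The neck and cell projections agree where the surfaces have been made to coincide. The difference between the mass of $S$ and the area of $u$ is the integral of $\mathsf e$. On level $j$, Lemmas 5.1 and 5.2 and (8.1) bound it by
$$C\int\big(\mathsf t^2+|y|^2\rho^{-2}+|H_u||y|\big)\lesssim\theta(2^{-j})^2 .$$
Hence $|\operatorname{Area}(u)-\mathbf M(S)|\lesssim\sum_j\delta\,4^{-\beta j}+r_1^2\lesssim\delta$. ∎

## 9. Proof of the main theorem

Theorems 1.4 and 1.5 combine as follows. Suppose $(S_i,\delta_i)$ is admissible, $e_i=|\mathbf M(S_i)-A|\to0$, and $\delta_i=o(e_i)$. Then along a subsequence, for some $l$,
$$\psi_l(e_i)\le C\sqrt{\delta_i}.\tag{9.1}$$

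*Proof of Theorem 1.2.* Suppose that links $S_i$ of minimizing cones have masses tending to $A$ but different from $A$. Since $\Phi(S_i)=0$, the pairs $(S_i,e_i^4)$ are admissible. This contradicts (9.1). ∎

*Proof of Theorem 1.3.* Suppose the theorem fails for some $A$. For each $i\ge2$, choose $\varepsilon_i<1/i$ so small that on $(0,2\varepsilon_i)$,
$$0\le(\psi_i^2)'\le\tfrac1{10},\qquad\psi_i\le\psi_l/i\ \text{ for all }l<i.$$
There is a cycle of mass $A+\bar e$, with $0<\bar e<\varepsilon_i$, for which $\Phi<\psi_i(\bar e)^2$. Define
$$\chi(e)=\psi_i\big(\min(e,2\bar e-e)\big)^2\ \text{ on }(0,2\bar e),\qquad\chi=0\ \text{ elsewhere}.$$
The functional $\Phi(S)-\chi(\mathbf M(S)-A)$ takes a negative value. It is lower semicontinuous, because $m/3-\chi(m-A)$ is increasing in $m$ and $\mathcal V$ is continuous in the flat topology. So it has a minimizer $S_i$, with $e_i=\mathbf M(S_i)-A\in(0,2\bar e)$.

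Put $\delta_i=\psi_i(e_i)^2$. Then $\Phi(S_i)\le\delta_i=o(e_i)$. Since $\chi$ has Lipschitz constant at most $\frac1{10}$, the pair $(S_i,\delta_i)$ is admissible. Now (9.1) gives
$$\psi_l(e_i)\le C\psi_i(e_i)\le C\psi_l(e_i)/i$$
for infinitely many $i$, a contradiction. ∎

*Proof of Theorem 1.1.* Take $x=0$, and let $S_r$ be $\partial(T\llcorner\mathbf B_r)$ rescaled to $\mathbb S$. For almost every small $r$,
$$\mathcal V(S_r)\le r^{-3}\|T\|(\mathbf B_r)\le\mathcal V(S_r)+C_0r^\alpha,\qquad\mathbf M(S_r)\le r^{-2}\tfrac d{dr}\|T\|(\mathbf B_r).$$
For a large constant $C_2$, the function
$$w(r)=r^{-3}\|T\|(\mathbf B_r)+C_2r^\alpha-A/3$$
is therefore nondecreasing, and
$$rw'(r)\ge3\Phi(S_r)+r^\alpha .$$
Choose $A$ so that $w(0^+)=0$. If $A=0$, every tangent cone is zero. Otherwise take $l$ and $\varepsilon$ from Theorem 1.3. The number $e=\mathbf M(S_r)-A$ satisfies
$$3w-Cr^\alpha\le e\le3w+3\Phi(S_r).$$
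For small $r$ there are three cases.

- If $w\le Cr^\alpha$, then $\psi_l(w)^2\le r^\alpha$.
- If $e\ge\varepsilon$, then $3\Phi(S_r)\ge\varepsilon/2\ge\psi_l(w)^2$.
- Otherwise $w\le e<\varepsilon$, and Theorem 1.3 gives $\Phi(S_r)\ge\psi_l(w)^2$.

In every case $rw'\ge\psi_l(w)^2$.

Put $w_j=w(2^{-j})$. Then $w_j-w_{j+1}\ge c\,\psi_l(w_{j+1})^2$ for large $j$. If $w_{j+1}\ge w_j/2$, this gives
$$\sqrt{w_j-w_{j+1}}\le C\,\frac{w_j-w_{j+1}}{\psi_l(w_j)}\le C\big(\varphi_l(w_j)-\varphi_l(w_{j+1})\big).$$
If $w_{j+1}<w_j/2$, then $\sqrt{w_j-w_{j+1}}\le C(\sqrt{w_j}-\sqrt{w_{j+1}})$. Hence $\sum_j\sqrt{w_j-w_{j+1}}<\infty$.

By the area formula, the radial projection to $\mathbb S$ of the part of $T$ in the $j$-th dyadic annulus has mass at most $\int|z^\perp|\,|z|^{-4}\,d\|T\|$. By Cauchy–Schwarz and the almost monotonicity formula [DSS1, Proposition 2.1], this integral is at most
$$C\sqrt{w_j-w_{j+1}}+C2^{-j\alpha/2}.$$
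These bounds are summable. Since $S_r-S_{r'}$ is the boundary of the radial projection of $T\llcorner(\mathbf B_r\setminus\mathbf B_{r'})$, the cycles $S_r$ converge in the flat norm as $r\to0$. Every tangent cone of $T$ at $0$ is the cone over their limit. ∎
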